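# Line parallelisms exist in every finite projective space of odd dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the lines of PG(n,q) can be partitioned into spreads for every odd n and every prime power q. We also determine the chromatic index of PG(n,q) for every even n ≥ 8 and every q. The constructions are explicit and use no computer search.

## 1. Introduction

A *spread* of PG(n,q) is a set of lines that partitions the points. A *parallelism* is a partition of all lines into spreads. Spreads exist exactly when n is odd, and it is a long-standing question whether parallelisms then always exist.

More generally, the *chromatic index* χ′(n,q) is the least number of colours in a *proper* colouring of the lines, that is, one in which meeting lines have different colours. It is the chromatic number of the Grassmann graph J_q(n+1,2). Write [n] = (qⁿ−1)/(q−1). Every point lies on [n] lines, so a parallelism exists if and only if χ′(n,q) = [n].

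**Previous results.** Parallelisms were known to exist in these cases:

- n = 3 and all q (Denniston [De]), and more generally n = 2ᵏ−1 and all q (Beutelspacher [Be]);
- all odd n and q = 2 (Baker [Ba]);
- all odd n and q ∈ {3,4,8,16} (Xu and Feng [XF], using computer searches).

The general question is recorded as open in [DT]; see also [Et, Problem 88] and [HT]. For instance, PG(5,5) was undecided.

For even n ≥ 4 one has χ′(n,q) ≥ [n]+q+1 (see [XF]), and Meszka [Me] proved equality for q = 2. For other q, Xu and Feng proved equality conditionally on hypotheses about PG(3,q) and PG(4,q). The general upper bound of [DT] is [n+1], about q times the lower bound.

**New results.**

**Theorem 1.** *For every odd n ≥ 3 and every prime power q, PG(n,q) has a parallelism.*

**Theorem 2.** *For every even n ≥ 8 and every prime power q, χ′(n,q) = [n]+q+1.*

We do not determine χ′(4,q) or χ′(6,q) for q ≥ 3. Apart from standard facts on finite fields, the proofs use only the existence of a parallelism of PG(3,q) [De, Be] and, for q = 2 in Theorem 2, Meszka's theorem.

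**Related work and method.** Löwen and Steinke [LS], building on work of Betten and Riesinger, study families of regular spreads of PG(3,ℝ) relative to one elliptic quadric Q in the Klein quadric, fixed pointwise by a circle group. They turn the covering of all lines into a covering problem attached to Q, which they check in a meridian section.

Our counting argument over finite fields resembles this approach. The quadric Q corresponds to a Desarguesian spread, and the circle group to the group of scalars from F_{q²}. We use regular spreads tangent to Q and ask for a q²-fold cover. In each meridian, the covering condition becomes a count of points on a circle, namely equation (2) below.

The passage from such a cover to higher dimensions follows Meszka [Me] and Xu and Feng [XF]. They need a "Property E" of PG(3,q), which they establish for q ∈ {2,3,4,8,16}. We show that a version with all multiplicities multiplied by q suffices, and that this version holds for every q.

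**Conventions.** From now on, dimensions are vector space dimensions over F_q. Points, lines, planes and solids have dimensions 1, 2, 3 and 4. A *partial spread* is a set of pairwise skew lines.

Put K = F_{q²}, x̄ = x^q and N(x) = x x̄. Fix a set R of representatives of K^×/F_q^× with 1 ∈ R, so that |R| = q+1. The one-dimensional K-subspaces of Kʳ form the Desarguesian spread D, which has [2r]/(q+1) lines.

## 2. A cover by tangent spreads

**Lemma 3.** *Let r ≥ 1. For each L ∈ D there is a list of q(q+1) spreads of Kʳ, with repetitions allowed, such that:*

1. *each spread in the list of L contains L and no other line of D;*
2. *each line not in D lies in exactly q² entries of all the lists together.*

*Proof.* The case r = 1 is trivial. Let r = 2 and L_∞ = 0×K. The lines skew to L_∞ are

$$\Lambda(c,b)=\{(x,\;cx+b\bar x):x\in K\},\qquad c,b\in K.$$

The map x ↦ cx+b x̄ is invertible if and only if N(c) ≠ N(b). The spread D consists of L_∞ and the lines L_p = Λ(p,0) for p ∈ K.

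For β ∈ K^×, the set

$$S(\infty,\beta)=\{L_\infty\}\cup\{\Lambda(c,\beta):c\in K\}$$

is a spread that shares only L_∞ with D. The K-linear map τ_p(x,y) = (y−px, x) preserves D and sends L_p to L_∞. Put S(p,β) = τ_p⁻¹S(∞,β). For a line M ∉ D and p ∈ K we have:

(1) M lies in S(p,β) for exactly one β if M is skew to L_p, and for no β otherwise.

Define the lists as follows.

- For L_p with p ∈ K, take S(p,β) once for each β ∈ K^× (the *ordinary* entries), and once more for each β ∈ R (the *extra* entries).
- For L_∞, take q copies of S(∞, β/N(β)) for each β ∈ R.

Every list has q²+q entries. Let M ∉ D, and note that M meets exactly q+1 lines of D.

*Case 1: M = Λ(c,b) with b ≠ 0.* By (1), M lies in q²−q−1 ordinary entries.

Put δ = N(c−p)−N(b). The line M is skew to L_p exactly when δ ≠ 0. In that case, inverting x ↦ (c−p)x+b x̄ gives

$$\tau_pM=\Lambda\big(\overline{(c-p)}/\delta,\;-b/\delta\big).$$

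Hence M ∈ S(p,β) if and only if b = −βδ.

Write b = sβ with β ∈ R and s ∈ F_q^×. This expression is unique, and δ ∈ F_q. So the extra entries containing M correspond to the solutions p ∈ K of

$$N(c-p)=s\,\big(sN(\beta)-1\big).\tag{2}$$

If sN(β) ≠ 1, there are q+1 solutions, and M lies in no entry of the list of L_∞. If sN(β) = 1, there is one solution, and M lies in q entries of that list. In both cases the total is (q²−q−1)+(q+1) = q².

*Case 2: M meets L_∞.* By (1), M lies in q²−q ordinary entries. It lies in no entry of the list of L_∞.

Write M = ⟨(0,y₀),(x₀,y₁)⟩ with x₀y₀ ≠ 0, and put z = y₁−px₀. Then τ_pM = ⟨(y₀,0),(z,x₀)⟩. This line equals Λ(c′,β) if and only if c′y₀+β ȳ₀ = 0 and c′z+β z̄ = x₀. Eliminating c′ shows that M ∈ S(p,β) if and only if

$$y_0\bar z-\bar y_0z=x_0y_0/\beta .$$

As p runs through K, so does z. The left side is F_q-linear in z with kernel F_q y₀, so its image is one-dimensional. Exactly one β ∈ R puts the right side in this image, and there are then q solutions z. The total is again q².

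Finally let r > 2. Carry out the construction in every two-dimensional K-subspace Z, and number the entries of each list. For L ∈ D, the subspaces Z containing L partition the points outside L. So the union, over these Z, of the i-th spread in the list of L is a spread of Kʳ. Take it as the i-th entry for L. A line M ∉ D lies in exactly one Z, its K-span, and hence in exactly q² entries. ∎

## 3. Lifting, and the proof of Theorem 1

Let V = U⊕W with dim U = k ≥ 2. A point outside U lies *over* its projection to W. The lines skew to U are the graphs {x+ψ(x) : x ∈ M}, where M is a line of W and ψ ∈ Hom(M,U). We call these graphs the *lifts* of M and identify them with the maps ψ.

A *code* is a k-dimensional subspace of Hom(M,U) whose nonzero members are injective. A coset of a code is a *class over M*. Evaluation at any nonzero x ∈ M maps a class bijectively onto U, so a class partitions the points over M. The qᵏ cosets of a code form a *resolution over M*.

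Codes exist. Identify U with the field F of order qᵏ, and identify ψ with the pair of its values on a basis of M. Then

$$C_\zeta=F\cdot(1,\zeta)\subset F^2\qquad(\zeta\in F\setminus \mathbb F_q)$$

is a code.

**Lemma 4.** *Let V = U⊕Kʳ with dim U = k ≥ 2. Let A_L (L ∈ D) be pairwise disjoint sets of (q+1)q^{k−1} colours, and let A₀ be a further set, disjoint from these. Suppose that the lines lying in at least one space U⊕L, L ∈ D, are properly coloured. Suppose also that every line of U⊕L not contained in U has its colour in A_L ∪ A₀. Then the colouring extends to a proper colouring of all lines of V without adding colours to these sets.*

*Proof.* Repeat each list of Lemma 3 exactly q^{k−2} times, and index the resulting list of L as (S_α), α ∈ A_L. The uncoloured lines are the lifts of the lines M ∉ D. Each such M lies in S_α for exactly qᵏ colours α. Assign these colours bijectively to the classes of a resolution over M.

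The newly coloured lines miss U. Consider a point over a point z of Kʳ, and a colour α ∈ A_L. If z ∈ L, no newly coloured line through the point has colour α. If z ∉ L, no previously coloured line through it has colour α. Exactly one newly coloured line does, since z lies on exactly one line of S_α. ∎

**Proof of Theorem 1.** Write n = 2r+1 and take dim U = 2. Choose a parallelism in each solid U⊕L, L ∈ D. Give the spread containing U a colour 0 common to all L, and give the other q²+q spreads the colours of A_L.

Two of these solids intersect only in U, so this colouring is proper. Lemma 4 extends it to V with

$$1+q(q+1)|D|=1+q[2r]=[n]$$

colours. Thus every colour class is a spread. ∎

## 4. Preparations for even n

### The lower bound

We recall the proof for completeness. Let n be even. A partial spread of PG(n,q) leaves h = 1+j(q+1) points uncovered, for some j ≥ 0.

A hyperplane misses qⁿ points in all, and misses 0 or q points of each line. So the number of uncovered points in it is congruent to j+1 modulo q. The average of this number over all hyperplanes is less than h/q. If j ≤ q−2, every hyperplane would contain at least j+1 > h/q uncovered points, which is impossible. Hence h ≥ q².

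Counting point-line incidences now gives

$$\chi'(n,q)\,\big([n+1]-q^2\big)\ge [n]\,[n+1].$$

Since ([n]+q)([n+1]−q²) − [n][n+1] = q−q³ < 0, we obtain χ′(n,q) ≥ [n]+q+1.

By [Me], **we may assume q ≥ 3 from now on.** Fix κ ∈ F_q∖{0,1}.

### An explicit parallelism of K²

The following is a coordinate form of the construction of Denniston and Beutelspacher.

Take an irreducible polynomial X²+a₁X+a₀ over F_q. Of the q elements of K with trace a₁, only two have norm a₀. So we can choose θ of trace a₁ and γ ≠ 0 with N(θ)−N(γ) = a₀. Then

$$N(s+t\theta)\ne N(t\gamma)\quad\text{for all }(s,t)\in\mathbb F_q^2\setminus\{0\}.$$

For a ∈ R and d ∈ K, it follows that L_∞ and the q² lines Λ(d+a(s+tθ), atγ) form a spread. Replace L_∞ and the q lines with t = 0 by the q+1 lines

$$\langle (x,dx),(0,ax)\rangle,\qquad x\in K^\times,$$

which partition the same points. Call the resulting spread H(a,d). It depends only on a and the coset d+F_q a.

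Every line M ∉ D lies in H(a,d) for exactly one a and one coset d+F_q a. Indeed, for M = Λ(c,b), the equation b = atγ determines a and t, and then c determines the coset. For M = ⟨(x,y),(0,z)⟩, the quotient z/x determines a, and the coset is y/x+F_q a.

### Switching reguli

**Lemma 5.** *Let dim P = 3 and dim M = 2. Let π₁,…,π_j be lines of P, with 1 ≤ j ≤ q. There are isomorphisms φ_i : M → π_i and partial spreads of P⊕M of the following three kinds:*

- *classes X₁,…,X_j over M;*
- *q³−jq² further classes over M;*
- *sets Z_{i,h} (1 ≤ i ≤ j, 1 ≤ h ≤ q²), each consisting of lifts of M and of q+1 other lines, one through each point of π_i.*

*Every lift of M lies in exactly one of these partial spreads. For fixed i, the other lines in the sets Z_{i,h} are precisely the lines ⟨x+y, φ_i(x)⟩ with 0 ≠ x ∈ M and y ∈ P, and each occurs for exactly one h.*

*Proof.* The lines π_i do not cover P. Choose a basis w₁,w₂,w₃ of P with w₃ on none of them, and identify Hom(M,P) with P².

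Let T be the companion matrix of an irreducible cubic. Thus Tw₁ = w₂, Tw₂ = w₃ and Tw₃ = w+εw₃, where 0 ≠ w ∈ ⟨w₁,w₂⟩ and ε ∈ F_q. Put T′ = gTg⁻¹ with g = diag(1,1,κ). Neither T nor T′ has an eigenvalue in F_q, so C = {(y,Ty)} and C′ = {(y,T′y)} are codes.

The map T′−T sends w₁, w₂, w₃ to 0, (κ−1)w₃, (κ⁻¹−1)w respectively. Therefore

$$C\cap C'=\langle\varphi\rangle\ \text{ with }\ \varphi=(w_1,w_2),\qquad 
\Omega:=C+C'=\{(y,z):z-Ty\in\langle w,w_3\rangle\}.$$

The hyperplane Ω contains (w₃,0) and (0,w₃).

Choose g_i ∈ GL(P) that fixes w₃, induces the identity on P/⟨w₃⟩, and maps ⟨w₁,w₂⟩ to π_i. Then g_iΩ = Ω. So the codes C_i = g_iC and C′_i = g_iC′ have sum Ω and intersection ⟨φ_i⟩, where φ_i = g_iφ has image π_i.

Let Ω₁,…,Ω_q be the cosets of Ω. For i > j, split Ω_i into q² cosets of C. These are the further classes.

For i ≤ j, let X_i be a coset of C′_i in Ω_i. Each of the q² cosets of C_i in Ω_i meets X_i in a set ψ+⟨φ_i⟩ of q lifts. In that coset of C_i, replace these lifts by the q+1 lines

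$$\langle x+\psi(x),\;\varphi_i(x)\rangle,\qquad 0\ne x\in M.$$

The new lines partition the union of π_i and the q removed lifts. The resulting partial spreads are the Z_{i,h}.

Every lift now occurs exactly once. For fixed x, evaluation at x maps X_i bijectively onto P. It therefore maps the cosets of ⟨φ_i⟩ in X_i bijectively onto P/⟨φ_i(x)⟩. This proves the last assertion. ∎

## 5. A local colouring

Let U ⊂ Y have dimensions 5 and 7. Let A and E be disjoint sets of colours with

$$|A|=(q+1)q^4,\qquad |E|=q^3+(q+1)^2,$$

and let ∗ be one more colour. We shall colour the lines of Y not contained in U, and at the same time absorb some lines of U into the colours of A.

A *fan* is a nonempty set B of fewer than q³ lines of U through a specified point u_B, together with pairwise distinct colours e_B and e(m) (m ∈ B) from E. For a point p on a line m ∈ B, the *label* of the flag (p,m) is e(m) if p = u_B, and e_B otherwise.

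**Proposition 6.** *Suppose that at most q fans are given, possibly none, and that no line is in two of them. Assume that:*

1. *some plane P of U is skew to all their lines;*
2. *they use at most q³ colours altogether;*
3. *distinct flags on the same point have distinct labels.*

*Then the lines of Y not contained in U, together with the lines of the fans, have a proper colouring by A ∪ E ∪ {∗} with the following properties. The lines of the fans have colours in A. At each point p of U, every colour outside A that occurs is the label of a flag on p.*

*Proof.* Write Y = P⊕K² with U = P⊕L_∞. In this proof, lifts and classes refer to the projection Y → K². Choose a set E₀ ⊂ E of q³ colours containing all labels.

**Step 1: the lines not contained in U.** Put I = (F_q×{1}) ∪ {(0,κ)}, a set of size q+1. Fix a point o of P, and index the lines of P through o as π_i (i ∈ I).

Apply Lemma 5 twice with M = K: once to the q lines π_{(s,1)}, and once to the single line π_{(0,κ)}. This defines φ_i : K → π_i for every i ∈ I.

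Name the colours of E∖E₀ by the pairs (a,i) ∈ R×I. Name those of A by the triples (a,d,h) ∈ R×K×{1,…,q²}. Say that (a,d,h) *belongs* to each line of H(a,d). Exactly q³ colours belong to each line of K² not in D.

Treat each line M ≠ L_∞ of K² by one of the following rules.

- **(a)** If M ∈ D, colour the classes of any resolution over M bijectively by E₀.
- **(b)** If M = Λ(c,atγ) with a ∈ R and t ∈ {1,κ}, identify M with K by (x,y) ↦ ax, and use the partial spreads of Lemma 5 for this value of t. For each i = (s,t) ∈ I, give X_i the colour (a,i), and give Z_{i,h} the colour (a, c−a(s+tθ), h). These triples are distinct and belong to M. Give the further classes the remaining colours belonging to M, bijectively.
- **(c)** Otherwise, colour the classes of any resolution over M bijectively by the colours belonging to M.

Finally, fix i₀ ∈ I, and delete the line through o from every set Z_{i,h} with i ≠ i₀.

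Every line not contained in U is now coloured exactly once. This is clear for lines skew to P. Any other such line meets P in a point u and projects to a point ⟨(x,y)⟩ with x ≠ 0. It can occur for only one index i = (s,t): the index with u ∈ π_i if u ≠ o, and i₀ if u = o. Exactly one a ∈ R satisfies φ_i(ax) ∈ u, and then exactly one c satisfies (x,y) ∈ Λ(c,atγ). By Lemma 5 the line occurs exactly once.

The colouring is proper. Each colour is used over the lines of a single spread of K², namely D, S(∞,atγ) or H(a,d), and on at most one partial spread over each line. So there is no conflict outside P. A colour (a,d,h) occurs on exactly one set Z_{i,h} for each i. After the deletions, these sets cover disjoint parts of P, so there is no conflict in P either.

The colours of E occur only on lifts of lines skew to L_∞. Such lifts miss U.

**Step 2: specifying the free choices.** Assign distinct cosets d+F_q ⊂ K to the fans. Consider a fan B with coset d+F_q, and the lines

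$$L_{d+t}\quad(t\in\mathbb F_q),\qquad \rho_x=\langle(x,dx),(0,x)\rangle\in H(1,d)\quad(x\in K^\times).$$

These fall under rules (a) and (c), so we may choose the resolutions over them and the assignment of colours to classes. Different fans involve different lines. The same q³ colours belong to all the ρ_x, and these sets of colours are disjoint for different fans.

Identify P with the field F of order q³, and take ω ∈ F∖F_q. Choose a basis x₀,x₁ of K such that u_B = ⟨(0,x₀)+y⟩ with y ∈ P. For v ∈ F, define linear maps f_v, g_v : K → Y as follows, where x = ξx₀+ηx₁ with ξ,η ∈ F_q:

$$f_v(x)=(0,x)+(\xi y+\eta v),\qquad g_v(x)=(x,dx)+(\xi\omega+\eta\omega^2)v .$$

In each formula the first summand lies in K² and the second in P. Put

$$m_v=f_v(K),\qquad \ell_{v,t}=(g_v+tf_v)(K),\qquad \lambda_{v,x}=\langle f_v(x),g_v(x)\rangle .$$

For fixed v, the q+1 lines m_v and ℓ_{v,t} (t ∈ F_q) partition the same point set as the q+1 lines λ_{v,x}. The m_v are all the lines of U through u_B that are skew to P. Choose v₀ with m_{v₀} ∉ B.

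We use the fact that cosets of distinct one-dimensional F-subspaces of F² meet in exactly one element.

*Over ρ_x.* In the basis (x,dx),(0,x), the lift λ_{v,x} is the pair ((ξω+ηω²)v, ξy+ηv). As v varies, these pairs run once through a coset of a one-dimensional F-subspace. Take the resolution given by a code C_ζ different from that subspace. Each class then contains exactly one λ_{v,x}. Name the colours belonging to the lines ρ_x as α_v (v ∈ F), and give the class of λ_{v,x} the colour α_v, for every x.

*Over L_{d+t}.* In the basis corresponding to x₀,x₁, the lift ℓ_{v,t} is the pair (ty+ωv, (ω²+t)v). Since ω has degree 3, we have (ω²+t)/ω ∉ F_q. So these lifts form a coset of the code C_{(ω²+t)/ω}. Take the resolution given by this code.

Let J_t be the coset containing ℓ_{v₀,t} of some different code C_ζ. It has exactly one line in each class of the resolution. Let σ_{v,t} be the line of J_t through the point ⟨g_v(x₀)+tf_v(x₀)⟩.

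As v varies, these points are distinct and lie over one point of L_{d+t}. Hence the σ_{v,t} are distinct and lie in distinct classes. Moreover σ_{v₀,t} = ℓ_{v₀,t}. We may therefore give the class {ℓ_{v,t} : v ∈ F} the colour e_B, and give the class of σ_{v,t} the colour e(m_v) whenever m_v ∈ B. The other classes receive the remaining colours of E₀.

**Step 3: recolouring.** For each fan B and each m_v ∈ B, make the following changes simultaneously.

| Lines | Old colour | New colour |
|---|---|---|
| m_v | none | α_v |
| ℓ_{v,t}, all t | e_B | α_v |
| λ_{v,x} with x ∉ F_q x₀ | α_v | e_B |
| λ_{v,x₀} | α_v | e(m_v) |
| σ_{v,t}, all t | e(m_v) | ∗ |

The colour α_v covers the same points as before, each once. The lines of colour ∗ lie in classes over pairwise skew lines of D∖{L_∞}, one class over each. So they are pairwise skew and miss U.

It remains to check the colours of E. The line λ_{v,x} meets U in ⟨f_v(x)⟩, and its other q points lie on the lines ℓ_{v,t}. In particular, distinct lines λ do not meet outside U, whether they come from the same fan or from different fans.

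If λ_{v,x} receives e_B, its q points outside U have just lost that colour, because the ℓ_{v,t} were recoloured. The q points of λ_{v,x₀} outside U have just lost the colour e(m_v), because the σ_{v,t} were recoloured. So there is no conflict outside U.

Finally, the new colour of λ_{v,x} is the label of the flag (⟨f_v(x)⟩, m_v). These are the only lines that meet U and have a colour outside A. By assumption 3 there is no conflict in U, and the stated properties hold. ∎

## 6. Proof of Theorem 2

Write n = 2r+4 with r ≥ 2, and let V = U⊕Kʳ with dim U = 5. Let E and ∗ be as in Section 5. Take further pairwise disjoint sets A_L (L ∈ D), each of (q+1)q⁴ colours.

**Lines of U coloured directly.** Fix a plane Π of U and a set E₁ ⊂ E of q³ colours. The lines of U skew to Π are the lifts of a complement of Π in U. Split them into q³ classes and colour these by E₁. Give the q²+q+1 lines of Π distinct colours from E₁. This colouring is proper.

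**The remaining lines of U.** Let Σ₀,…,Σ_q be the solids of U containing Π. For each point u of Π, there are q³+q² lines of U that meet Π exactly in u. Let B′(u) consist of the 2q² of them that lie in Σ₀ or Σ₁, and let B″(u) consist of the other (q−1)q². Both sets have at most q³−q² lines.

We make these sets into fans with centre u. Choose distinct colours e_u ∈ E∖E₁ for the points u of Π, which is possible because q²+q+1 ≤ (q+1)². Put e_{B′(u)} = e_{B″(u)} = e_u.

Call a colour of E *available at u* if it is neither e_u nor the colour of a line of Π through u. Exactly q+2 colours are unavailable, so at least q³+q² are available. Order E linearly. As the colours e(m), use the first 2q² available colours for B′(u), and the last (q−1)q² available colours for B″(u). Then:

(3) At every point p of U, the labels of all flags on p and the colours of all directly coloured lines through p are pairwise distinct.

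For p ∈ Π, this follows from the choice of the e(m). For p ∉ Π, the labels are the distinct colours e_u, which lie outside E₁.

**Distributing the fans.** Partition the points of Π into q+2 sets of at most q points each. For each such set Γ, we claim that both families

$$\{B'(u):u\in\Gamma\}\qquad\text{and}\qquad\{B''(u):u\in\Gamma\}$$

satisfy the hypotheses of Proposition 6.

1. Some line of Π misses Γ, because a point of Π outside Γ lies on q+1 lines of Π. Take a plane P ≠ Π through such a line, inside Σ₂ for the first family and inside Σ₀ for the second. A line of the family meets that solid only in a point of Γ, so it is skew to P.
2. The colours e(m) of the family lie among the first, respectively the last, q³−q²+q+2 colours of E. Together with the e_u, the family uses at most q³−q²+2q+2 colours. This is at most q³, since q ≥ 3.
3. This follows from (3).

There are 2(q+2) families, and

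$$2(q+2)\le q^2+1\le |D|$$

because q ≥ 3 and r ≥ 2. Assign the families to distinct lines L ∈ D, and assign the empty family to every other L. Apply Proposition 6 to each Y = U⊕L, with A = A_L.

Every line lying in some U⊕L is now coloured. Different spaces U⊕L intersect only in U, and the sets A_L are disjoint. Hence (3) shows that the combined colouring is proper.

Lemma 4, with k = 5 and A₀ = E ∪ {∗}, extends it to all lines of V. The number of colours is

$$(q+1)q^4|D|+|E|+1=q^4[n-4]+q^3+q^2+2q+2=[n]+q+1 .$$

This equals the lower bound of Section 4. ∎
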